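# On the Double Exponent of Real Quantifier Elimination

Claude

*Autonomous unpublished manuscript*

## Abstract

In 1988, Davenport and Heintz showed that quantifier elimination over the real numbers is doubly exponential. The double exponent itself has remained undetermined. For $v$ variables, cylindrical algebraic decomposition gives the upper bound $v+O(1)$, while the best lower bound, due to Brown and Davenport, is $v/3+O(1)$. We close this gap by adapting the "pivot" with which Fagin, Lenchner, Vyas and Williams save quantifiers in expressing $s$-$t$ connectivity. First we give a formula with $n$ quantifiers and $O(n)$ linear atoms that defines $2^{2^n}$ isolated points. We then prove a new upper bound on the sets defined by arbitrary quantified formulas. Finally, we show that the two methods meet for every quantifier prefix. With one free variable, fixed blocks of sizes $k_1,\dots,k_\omega$, and $s$ polynomials of degree $d$, the largest possible number of connected components is $\Theta\big((sd)^{(k_1+1)\cdots(k_\omega+1)}\big)$. We also find the exact exponent for any number of free variables.

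## 1 Introduction

In 1988 Davenport and Heintz [9] constructed short first-order formulas over the real numbers all of whose quantifier-free equivalents are doubly exponentially long. This explained the doubly exponential cost of Collins's cylindrical algebraic decomposition (henceforth CAD) [6] as a method of quantifier elimination (henceforth QE). It did not determine that cost. Writing $m$ for the number of polynomials, $d$ for their degree, $n$ for the number of variables and $a$ for the number of alternations, Davenport [8] puts the remaining question as follows:

> "The complexity of QE (and hence CAD) is doubly exponential in $n$, more precisely $d^{2^{e_d}}m^{2^{e_m}}$ where $e_d$ and $e_m$ depend non-trivially on $n$ (or on $a$). What are $e_d$, $e_m$?"

We shall write $v$ for the number of variables and $s$ for the number of polynomials. Modern versions of CAD give $e_d,e_m\le v+O(1)$ [3, 7, 16]. The construction of Davenport and Heintz has double exponent $v/5+O(1)$. That of Brown and Davenport [4], which uses linear polynomials, has double exponent $v/3+O(1)$, and to our knowledge it has not been improved. Since the disagreement is in the top exponent, the known upper bound is not even quasi-polynomial in the known lower bound.

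Throughout, we consider formulas

$$\Phi(y)=Q_1x^1\,Q_2x^2\cdots Q_\omega x^\omega\ \varphi(y,x^1,\dots,x^\omega).\tag{1}$$

Here $y$ is a tuple of $\ell\ge1$ free variables, $x^i$ is a block of $k_i\geq 1$ variables, and the quantifiers $Q_i\in\{\exists,\forall\}$ alternate. The *matrix* $\varphi$ is a Boolean combination of sign conditions on at most $s$ real polynomials of total degree at most $d$, where $s,d\ge1$. We allow $\omega=0$. Put

$$n=k_1+\dots+k_\omega,\qquad v=n+\ell,\qquad N=(k_1+1)\cdots(k_\omega+1).$$

Note that $N\le2^n$, with equality when each block is a single variable.

The following standard observation turns a count of points into a lower bound for QE.

**Proposition 1.** *Suppose that a quantifier-free formula in one variable defines a set of exactly $M$ positive numbers. Then the degrees of its nonzero polynomials sum to at least $M$, and these polynomials have at least $M$ monomials in total.*

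*Proof.* Near a point at which none of these polynomials vanishes, the truth value of the formula is constant. So each of the $M$ points is a root of one of them. A nonzero polynomial has no more roots than its degree, and by Descartes' rule it has fewer positive roots than monomials. ∎

### Summary of Results

Our first result shows that every single quantifier can square the size of the output.

**Theorem** (Theorem 4, Section 2). *For all $n,q,d\ge1$ there is a formula with one free variable, $n$ quantifiers and $O(qn)$ atoms of degree at most $d$ that defines a set of exactly $(qd)^{2^n}$ points.*

Hence $e_d,e_m\ge v-1$, and the answer to Davenport's question is that **both double exponents are $v+O(1)$**. For CAD the lower bound holds in every variable order at once (Corollary 5).

Next we ask what a given quantifier prefix can define. The known elimination bounds determine the exponent of $d$ only up to a factor $2^{O(\omega)}$. We remove this factor from the bounds on the defined set.

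**Theorem** (Theorem 12, Section 3). *The boundary of the set defined by (1) lies in a hypersurface of degree at most $(128v^2sd)^N$.*

Finally, we show that the two methods give the same exponent for every prefix. Let

$$E=\begin{cases}\ell N&\text{if }Q_1=\forall\text{ or }\omega=0,\\[2pt] (\ell+k_1)N/(k_1+1)&\text{if }Q_1=\exists.\end{cases}\tag{2}$$

For one free variable, $E=N$ in both cases.

**Theorem** (Theorem 13, Section 4). *For every prefix, every $\ell$ and $d$, and every $s\ge12v^4$, the largest number of connected components of a set defined by (1) lies between $\big(sd/(24v^4)\big)^E$ and $(128v^2sd)^E$.*

In the rest of this section we describe the game behind the lower bounds and review related work. Sections 2, 3 and 4 prove the three theorems in turn, and Section 5 lists some questions that remain.

### 1.1 Pivots and the Cutting Game

The constructions of [4, 9] iterate a function $f$. If $R(a,b)$ says that $f^m(a)=b$, then $f^{2m}(a)=b$ is expressed by

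$$\exists z\,\forall a'\,\forall b'\ \big[\big((a',b')=(a,z)\vee(a',b')=(z,b)\big)\to R(a',b')\big].$$

Even when $a$ and $b$ are single reals, a doubling costs three variables, two of which merely copy values that are already present.

Fagin, Lenchner, Vyas and Williams [11] avoid the copying in their formulas for $s$-$t$ connectivity. A single universal variable, the *pivot*, names one of the gaps in the path built so far. The next existential variables subdivide that gap, and the matrix works out from the pivots which earlier variables are its endpoints. They triple the length of the path with three quantifiers. Applied directly, this would give $3^{n/3}\approx2^{0.528n}$ iterations of $f$ from $n$ quantifiers.

Two further savings bring this up to $2^n$. Since $f$ is a function, an inequation $f^m(a)\ne b$ can be subdivided just as an equation can, so both players can subdivide. Moreover, one real number can hold both a pivot and a subdivision point, so no variable need be spent on pivoting. The following game captures the first saving.

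Let $I=[0,1]$ and $f:I\to I$. A *claim of length $m$* with endpoints $a,b\in I$ is a statement of one of two kinds, $f^m(a)=b$ or $f^m(a)\ne b$. Let $\omega\ge1$ and put $N_i=\prod_{j\ge i}(k_j+1)$, so that $N_1=N$ and $N_{\omega+1}=1$.

The *cutting game* has two players and $\omega$ rounds. At the start of round $i$, one player holds a claim $C_i$ of length $N_i$, whose endpoints we call $z_{i,0}$ and $z_{i,k_i+1}$. The holder chooses *cut points* $z_{i,1},\dots,z_{i,k_i}\in I$. These determine *pieces* $C_{i,0},\dots,C_{i,k_i}$, where $C_{i,j}$ is a claim of length $N_{i+1}$ with endpoints $z_{i,j},z_{i,j+1}$. The pieces with $j<k_i$ are equations, and the last piece is of the same kind as $C_i$.

If $i<\omega$, the other player now chooses a pivot $p_i\in\{0,\dots,k_i\}$ and becomes the holder of $C_{i+1}=\neg C_{i,p_i}$. If $i=\omega$, the holder wins if all the pieces are true, and loses otherwise.

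**Lemma 2.** *The holder of $C_i$ has a winning strategy if $C_i$ is true, and the other player has one if $C_i$ is false.*

*Proof.* The pieces with $j<k_i$ are all true exactly when $z_{i,j}=f^{jN_{i+1}}(z_{i,0})$ for $1\le j\le k_i$. For these cut points the last piece is equivalent to $C_i$. So the holder can make all the pieces true if and only if $C_i$ is true. This proves the lemma for $i=\omega$.

For $i<\omega$ we use downward induction. If all the pieces are true, every pivot leaves the other player holding a false claim. If some piece is false, the other player selects it and holds a true claim. ∎

### 1.2 Related Work in Complexity

Doubly exponential lower bounds for linear formulas go back to Weispfenning [20]. Brown and Davenport [4] iterate the tent map, and they also give sets of polynomials whose CAD is doubly exponential in every variable order. Davenport [7] surveys the subject.

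The sharpest general algorithms are those of Renegar [18] and of Basu, Pollack and Roy [1], [2, Chapter 14]. The latter produces $s^Nd^{O(k_1)\cdots O(k_\omega)}$ polynomials of degree $d^{O(k_1)\cdots O(k_\omega)}$. Thus the exponent of $s$ in our upper bound is already known. What is new is that this exponent is attained, and that the exponent of $d$ is the same number. Bounds from block elimination remain in current use, for instance in learning theory [17].

Gabrielov, Vorobjov and Zell [15] bound the Betti numbers of quantified sets without eliminating quantifiers. Their exponent is $O(2^\omega\ell k_1\cdots k_\omega)$, and their matrix must define an open or a closed subset of a cube. Our upper bound concerns only components and the boundary, but it has the exact exponent and applies to every matrix.

Several of our ingredients have appeared elsewhere. Disputes over a deterministic computation are settled by subdivision in the refereed games of Feige and Kilian [12]. Fortnow and van Melkebeek [13] use determinism to save one alternation per subdivision. Carmosino et al. [5] halve a linear order with each of a sequence of alternating quantifiers. In Section 3, the use of one scale per dimension is in the spirit of the compact approximations of Gabrielov and Vorobjov [14]. The deformation in Lemma 10 is standard in the critical point method [2, Chapter 12].

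## 2 Lower Bounds: One Quantifier per Doubling

Fix integers $q,d\ge1$. Let $T_d$ be the Chebyshev polynomial, so that $T_d(\cos\theta)=\cos d\theta$, and put $T(u)=\frac12\big(1+T_d(2u-1)\big)$. Then $T$ maps $I$ to $I$, and each value in $(0,1)$ has exactly $d$ preimages in $I$, all lying in $(0,1)$. From now on

$$f(a)=T(qa-\lfloor qa\rfloor)\qquad(a\in I).$$

Each value in $(0,1)$ has exactly $qd$ preimages under $f$, all lying in $(0,1)$. Therefore

$$f^m(y)=\tfrac12\ \text{ has exactly }(qd)^m\text{ solutions in }I,\text{ all lying in }(0,1).\tag{3}$$

For $a,b\in I$, the relation $f(a)=b$ is expressed by

$$G(a,b)=\bigvee_{r=0}^{q}\big(r\le qa<r+1\ \wedge\ b=T(qa-r)\big).$$

This formula uses $2q+3\le5q$ polynomials of degree at most $d$.

### 2.1 Two Quantifiers

We start with the smallest case that needs a pivot. With $z_1$ and $z_2$ ranging over $I$, the equation $f^4(a)=b$ is equivalent to

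$$\forall z_1\Big[\exists z_2\big(G(a,z_2)\wedge\neg G(z_2,z_1)\big)\ \vee\ \exists z_2\big(G(z_1,z_2)\wedge G(z_2,b)\big)\Big].$$

Indeed, the first disjunct says that $f^2(a)\ne z_1$, and the second that $f^2(z_1)=b$. Now let a single variable $x_2$ range over $[0,1]\cup[2,3]$. If $x_2\in[0,1]$ we read it as a witness $z_2=x_2$ for the first disjunct. If $x_2\in[2,3]$ we read it as a witness $z_2=x_2-2$ for the second. So $x_2$ serves as both pivot and cut point.

### 2.2 The Generic Case

Let $\kappa=\max(k_1,\dots,k_\omega,\ell-1)$ and $J=\bigcup_{j=0}^\kappa[2j,2j+1]$. For $x\in[2j,2j+1]$ put $\operatorname{tag}(x)=j$ and $\operatorname{val}(x)=x-2j$. Choosing a point of $J$ amounts to choosing a tag in $\{0,\dots,\kappa\}$ and, independently, a value in $I$. For $u,u'\in J$, the relation $f(\operatorname{val}u)=\operatorname{val}u'$ is expressed by

$$\Gamma(u,u')=\bigvee_{j,j'=0}^{\kappa}\big(2j\le u\le2j+1\ \wedge\ 2j'\le u'\le2j'+1\ \wedge\ G(u-2j,u'-2j')\big).$$

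**Lemma 3.** *For every prefix with $Q_1=\forall$ there is a formula with that prefix and free variables $y_1,\dots,y_\ell,b$ which expresses*

$$y_1,\dots,y_\ell,b\in I\quad\text{and}\quad f^N(y_1)=\dots=f^N(y_\ell)=b.$$

*Its matrix is a Boolean combination of comparisons of variables with the integers $0,\dots,2\kappa+1$ and of formulas $\Gamma(u,u')$, where $u,u'$ are variables and $u$ is not $b$.*

*Proof.* Suppose first that the free variables lie in $I$ and that the quantified variables range over $J$. We read an assignment to $x^1,\dots,x^\omega$ as a play of the cutting game in which the player $Q_i$ holds $C_i$:

- The first claim $C_1$ is $f^N(y_t)\ne b$, where $t=\min(\operatorname{tag}(x^1_1)+1,\ell)$.
- The cut points of round $i$ are $z_{i,j}=\operatorname{val}(x^i_j)$ for $1\le j\le k_i$.
- The pivot after round $i<\omega$ is $p_i=\min(\operatorname{tag}(x^{i+1}_1),k_i)$.

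In the cutting game, the pivot $p_i$ and the cut points of round $i+1$ are chosen consecutively by the same player. So a choice of the block $x^{i+1}$ is a turn of that player, and every possible turn arises in this way. Likewise, the choice of $x^1$ lets $\forall$ pick any $t$ and any cut points.

Let $\varphi_0$ say that $\exists$ wins the play. The tags determine the kind of each final piece, and which two variables supply its endpoints. Its left endpoint is never supplied by $b$. The final pieces have length 1, so $\Gamma$ tests them. Hence $\varphi_0$ is a Boolean combination of the required form.

The quantified formula holds exactly when $\exists$ has a winning strategy. By Lemma 2, this happens exactly when the claim $f^N(y_t)\ne b$ is false for every $t$.

To let all variables range over $\mathbb R$, we take as the matrix

$$y_1,\dots,y_\ell,b\in I\ \wedge\ \Big(x^1\in J^{k_1}\to\big(x^2\in J^{k_2}\wedge(\cdots\varphi_0\cdots)\big)\Big),\tag{4}$$

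with $\to$ after each universal block and $\wedge$ after each existential block. No guard mentions a later variable, so this has the effect of restricting each quantifier to $J$. ∎

### 2.3 A Formula of Linear Length

When the blocks are single variables, the matrix can be made short.

**Theorem 4.** *For all $n,q,d\ge1$ there is a formula $\Phi_n(y)$ with $n$ quantifiers and $O(qn)$ atoms that defines a set of exactly $(qd)^{2^n}$ points of $(0,1)$. Each of its polynomials has integer coefficients, has degree at most $d$, and involves at most two variables. For $q=2$ and $d=1$ the coefficients are bounded independently of $n$.*

*Proof.* Apply Lemma 3 with $\ell=1$ and the prefix $\forall x_1\exists x_2\forall x_3\cdots$ of $n$ quantifiers. Then $N=2^n$, $\kappa=1$ and $p_i=\operatorname{tag}(x_{i+1})$. We write out $\varphi_0$.

The left endpoint of $C_n$ is $\operatorname{val}(x_i)$ for the largest $i<n$ with $p_i=1$, or $y$ if there is no such $i$. The right endpoint is $\operatorname{val}(x_i)$ for the largest $i<n$ with $p_i=0$. If there is no such $i$ then it is $b$, and we set $i=0$. For this last index $i$, the claim $C_{i+1}$ is an inequation. All later pivots equal 1, so the kind of the claim changes in every later round. Hence $C_n$ is an equation exactly when $n-i$ is even.

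Let $\Gamma^{(r)}$ denote $\Gamma$ for even $r$ and $\neg\Gamma$ for odd $r$. Define $\lambda_0=\Gamma(y,x_n)$ and $\rho_0=\Gamma^{(n)}(x_n,b)$, and for $1\le i<n$ define

$$\begin{aligned}\lambda_i&=\big(x_{i+1}\ge2\wedge\Gamma(x_i,x_n)\big)\ \vee\ \big(x_{i+1}<2\wedge\lambda_{i-1}\big),\\ \rho_i&=\big(x_{i+1}<2\wedge\Gamma^{(n-i)}(x_n,x_i)\big)\ \vee\ \big(x_{i+1}\ge2\wedge\rho_{i-1}\big).\end{aligned}$$

Then $\lambda_{n-1}$ and $\rho_{n-1}$ express the two final pieces. So we may take $\varphi_0$ to be $\lambda_{n-1}\wedge\rho_{n-1}$ when $n$ is even, and its negation when $n$ is odd.

This formula contains $2n$ copies of $\Gamma$, each with $O(q)$ atoms. The remaining tests and the guards (4) add $O(n)$ atoms. Substitute $b=\frac12$ and clear denominators. The count of points is (3), and the remaining assertions can be read off from $\Gamma$. ∎

**Corollary 5.** *Let $n,q,d\ge1$ and $v=n+1$.*

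1. *Every quantifier-free equivalent of $\Phi_n$ has at least $(qd)^{2^n}$ monomials, and the degrees of its polynomials sum to at least $(qd)^{2^n}$.*
2. *There is a formula with two free variables, $n$ quantifiers and $O(n)$ atoms of degree at most $d$, every quantifier-free equivalent of which contains a polynomial of degree at least $d^{2^n}$.*
3. *There is a set of $O(qv^2)$ polynomials of degree at most $d$ in $v$ variables for which every sign-invariant CAD, in every variable order, has at least $(qd)^{2^{v-1}}$ cells.*

*Proof.* Part 1 is Proposition 1.

For part 2, take $q=1$ and leave $b$ free. The defined set is the graph of $f^N$, where $N=2^n$. It has empty interior, so each of its points is a zero of a nonzero polynomial in any quantifier-free definition. Since $f=T$ on $[0,1)$, we have $f^N(y)=T^N(y)$ for all but finitely many $y\in I$, where $T^N$ is the $N$th iterate of $T$. So one of these polynomials vanishes at infinitely many points $(y,T^N(y))$. It is then divisible by $b-T^N(y)$, which has degree $d^N$.

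For part 3, note that up to renaming of variables $\Phi_n$ contains only $O(q)$ polynomials, each in at most two variables. Take all their renamings among $v$ variables. This set is invariant under permutations of the variables, so we may assume that the order is $y,x_1,\dots,x_n$. In a sign-invariant CAD the matrix of $\Phi_n$ has constant truth value on each cell. By cylindricity, the set defined by $\Phi_n$ is a union of cells of the induced decomposition of the $y$-line. Each of its points is therefore a cell of that decomposition. ∎

Fixing $v$ and letting $q$ or $d$ grow shows that $e_m\ge v-1$ and $e_d\ge v-1$, both for QE and for CAD.

## 3 Upper Bounds: Separating Compact Sets

Our aim in this section is to show that a block of $k$ quantifiers raises degrees to the power $k+1$ and no more. For the projection of a bounded open set this follows from a count of critical points. The difficulty is that the sets met along the way are neither open nor closed. Their lower-dimensional parts cannot be discarded, because these may project onto sets of full dimension. We therefore do not describe these sets exactly. We only separate their compact subsets from compact subsets of their complements.

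We use the following standard facts. The first three can be found in [10, Chapters 3, 4 and 6], and the fourth is the case of one polynomial in Warren's theorem [19]. We write $Z(P)$ for the real zero set of $P$.

- **(F1)** The domain of a semi-algebraic map has a finite semi-algebraic partition such that the map is continuous on each part.
- **(F2)** A nonempty semi-algebraic set $C$ satisfies $\dim\overline C=\dim C$ and $\dim(\overline C\setminus C)<\dim C$.
- **(F3)** The projection of a semi-algebraic set onto its image has a semi-algebraic section.
- **(F4)** If $P\ne0$ has degree at most $D\ge1$, then $\mathbb R^m\setminus Z(P)$ has at most $6(2D)^m$ connected components.

**Definition 6.** An open set $U\subseteq\mathbb R^m$ is a *$D$-region* if $\partial U\subseteq Z(P)$ for some nonzero polynomial $P$ of degree at most $D$. It *separates $K$ from $L$* if $K\subseteq U$ and $\overline U\cap L=\emptyset$. A set $A\subseteq\mathbb R^m$ is *$D$-separable* if every compact $K\subseteq A$ can be separated from every compact $L\subseteq\mathbb R^m\setminus A$ by a $D$-region.

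The union or intersection of a $D$-region and a $D'$-region is a $(D+D')$-region. If $U$ is a $D$-region separating $K$ from $L$, then $\mathbb R^m\setminus\overline U$ is a $D$-region separating $L$ from $K$. Hence the complement of a $D$-separable set is $D$-separable.

### 3.1 Quantifier-Free Formulas

The first lemma lets us assume, at the price of a factor $m+1$, that a given semi-algebraic map is continuous on $K$.

**Lemma 7.** *Let $A\subseteq\mathbb R^m$, and let $\sigma:\mathbb R^m\to\mathbb R^p$ be semi-algebraic. Suppose that every compact $K\subseteq A$ with $\sigma|_K$ continuous can be separated from every compact $L\subseteq\mathbb R^m\setminus A$ by a $D$-region. Then $A$ is $(m+1)D$-separable.*

*Proof.* We first construct closed semi-algebraic sets $\mathbb R^m=F_m\supseteq\dots\supseteq F_0\supseteq F_{-1}=\emptyset$ such that $\dim F_j\le j$ and the restriction of $\sigma$ to $F_j\setminus F_{j-1}$ is continuous.

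Given $F_j$, partition it by (F1) into finitely many sets $C$ on which $\sigma$ is continuous. Let $F_{j-1}$ be the closure of the union of the sets $\overline C\setminus C$. By (F2) it has dimension less than $j$, and it is empty if $j=0$. The sets $C\setminus F_{j-1}=\overline C\setminus F_{j-1}$ form a finite partition of $F_j\setminus F_{j-1}$ into relatively closed sets. So $\sigma$ is continuous on $F_j\setminus F_{j-1}$.

Now let $K\subseteq A$ and $L\subseteq\mathbb R^m\setminus A$ be compact. We choose $D$-regions $U_0,\dots,U_m$, with closures disjoint from $L$, such that $K\cap F_j\subseteq U_0\cup\dots\cup U_j$ for each $j$. Given $U_0,\dots,U_{j-1}$, the set

$$K_j=(K\cap F_j)\setminus(U_0\cup\dots\cup U_{j-1})$$

is compact and lies in $F_j\setminus F_{j-1}$. So $\sigma|_{K_j}$ is continuous, and we let $U_j$ separate $K_j$ from $L$. Then $U_0\cup\dots\cup U_m$ is an $(m+1)D$-region separating $K$ from $L$. ∎

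**Lemma 8.** *A set $A\subseteq\mathbb R^m$ defined by a quantifier-free formula with at most $s$ polynomials of degree at most $d$ is $4(m+1)sd$-separable.*

*Proof.* We may assume that the polynomials $P_i$ are nonconstant. We apply Lemma 7, with $\sigma(z)$ the vector of signs of the $P_i(z)$.

Let $K\subseteq A$ be compact with $\sigma|_K$ continuous, and let $L$ be a compact set disjoint from $A$. Each set $\{z\in K:P_i(z)\ne0\}$ is closed in $K$. So there is a $\delta>0$ such that at every point of $K$, each $P_i$ either vanishes or exceeds $\delta$ in absolute value. For $\tau\in\sigma(K)$ and $\varepsilon>0$, put

$$U_{\tau,\varepsilon}=\{z:\ \tau_iP_i(z)>\delta\text{ whenever }\tau_i\ne0,\ \text{ and }|P_i(z)|<\varepsilon\text{ whenever }\tau_i=0\}.$$

The closures of these sets decrease as $\varepsilon\to0$. Their intersection consists of points with sign vector $\tau$, and so lies in $A$. Since $L$ is compact, for small $\varepsilon$ these closures miss $L$, for each of the finitely many $\tau$. Then $\bigcup_\tau U_{\tau,\varepsilon}$ separates $K$ from $L$. Its boundary lies in the zero set of $\prod_i(P_i^2-\delta^2)(P_i^2-\varepsilon^2)$, which has degree at most $4sd$. ∎

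### 3.2 One Block of Quantifiers

Let $\pi:\mathbb R^m\times\mathbb R^k\to\mathbb R^m$ be the projection $(y,x)\mapsto y$. We need to know that degree bounds survive passage to a limit.

**Lemma 9.** *Let $R_1,R_2,\dots$ be nonzero polynomials on $\mathbb R^m$ of degree at most $D$, and let $X\subseteq\mathbb R^m$. Suppose that every open ball centred at a point of $X$ contains a zero of $R_j$ for all large $j$. Then $X\subseteq Z(R)$ for some nonzero $R$ of degree at most $D$.*

*Proof.* Scale each $R_j$ so that its coefficient vector has norm 1. A subsequence converges, uniformly on compact sets, to a nonzero polynomial $R$ of degree at most $D$. This $R$ has a zero in every closed ball centred at a point of $X$, so it vanishes on $X$. ∎

**Lemma 10.** *Let $D\geq1$ be an integer, and let $U\subseteq\mathbb R^m\times B$ be a $D$-region, where $B\subseteq\mathbb R^k$ is bounded. Then $\pi(U)$ is a $(2D+2)^{k+1}$-region.*

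*Proof.* Let $\partial U\subseteq Z(P)$, where $P\neq0$ has degree at most $D$, and put $h=2D+2$. For $\eta,\varepsilon>0$ define

$$H=P^2-\eta\,(x_1^h+\dots+x_k^h),\qquad U_{\eta,\varepsilon}=\{(y,x)\in U:H(y,x)>\varepsilon\}.$$

We have $H\le0$ on $\partial U$, so the closure of $U_{\eta,\varepsilon}$ lies in $U$. We first bound the degree of the boundary of the open set $\pi(U_{\eta,\varepsilon})$.

Let $y_0$ be a point of this boundary. Since $B$ is bounded, some point $(y_0,x_0)$ lies in the closure of $U_{\eta,\varepsilon}$. Thus $(y_0,x_0)\in U$ and $H(y_0,x_0)\ge\varepsilon$. Since $y_0\notin\pi(U_{\eta,\varepsilon})$, we also have $H(y_0,x)\le\varepsilon$ for all $x$ near $x_0$. So $x_0$ is a local maximum of $H(y_0,\cdot)$ with value $\varepsilon$. At $(y_0,x_0)$ we therefore have

$$H=\varepsilon\qquad\text{and}\qquad x_i^{h-1}=\frac{2}{\eta h}\,P\,\frac{\partial P}{\partial x_i}\quad(1\le i\le k).\tag{5}$$

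The right-hand sides of the last $k$ equations have total degree less than $h-1$. Used as rewriting rules, they replace any monomial divisible by some $x_i^{h-1}$ by monomials of lower total degree in $(y,x)$. So for each $\alpha\in\{0,\dots,h-2\}^k$ we can rewrite $x^\alpha H$ as

$$\sum_{\beta\in\{0,\dots,h-2\}^k}W_{\alpha\beta}(y)\,x^\beta,\qquad\deg W_{\alpha\beta}\le h+|\alpha|-|\beta|.$$

Here $W_{\alpha\beta}=0$ if the bound is negative. The matrix $W$ depends on $\eta$ but not on $\varepsilon$, $y_0$ or $x_0$. By (5), the vector $(x_0^\beta)_\beta$, whose entry at $\beta=0$ is 1, is an eigenvector of $W(y_0)$ with eigenvalue $\varepsilon$. Hence $y_0$ is a zero of

$$R_{\eta,\varepsilon}(y)=\det\big(\varepsilon\,\mathrm{Id}-W(y)\big).$$

In each term of this determinant the contributions $|\alpha|-|\beta|$ cancel, so $\deg R_{\eta,\varepsilon}\le h(h-1)^k\le h^{k+1}$. For fixed $\eta$, the value $R_{\eta,\varepsilon}(0)$ is a monic polynomial in $\varepsilon$. So $R_{\eta,\varepsilon}\ne0$ for all but finitely many $\varepsilon$.

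Now choose $\eta_j,\varepsilon_j\to0$ such that $R_j=R_{\eta_j,\varepsilon_j}$ is nonzero, and write $U_j=U_{\eta_j,\varepsilon_j}$. Let $y_0\in\partial\pi(U)$, and let $B'$ be an open ball centred at $y_0$. The open set $U\cap\pi^{-1}(B')$ is nonempty, so it contains a point $(y_1,x_1)$ at which $P\ne0$. This point lies in $U_j$ for all large $j$. On the other hand $y_0\notin\pi(U)$, because $\pi(U)$ is open, and so $y_0\notin\pi(U_j)$. Thus for large $j$ the segment from $y_0$ to $y_1$ meets $\partial\pi(U_j)$, and so $R_j$ has a zero in $B'$. Lemma 9 completes the proof. ∎

**Lemma 11.** *Let $A\subseteq\mathbb R^m\times\mathbb R^k$ be semi-algebraic and $D$-separable, where $D\ge3$ is an integer. Then $\{y:\exists x\,(y,x)\in A\}$ and $\{y:\forall x\,(y,x)\in A\}$ are $(m+1)(4D)^{k+1}$-separable.*

*Proof.* By taking complements, it suffices to treat $\pi(A)$. By (F3) there is a semi-algebraic map $\sigma:\mathbb R^m\to\mathbb R^k$ with $(y,\sigma(y))\in A$ for all $y\in\pi(A)$. We apply Lemma 7 to $\pi(A)$ and $\sigma$.

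Let $K\subseteq\pi(A)$ be compact with $\sigma|_K$ continuous, and let $L$ be a compact set disjoint from $\pi(A)$. The graph of $\sigma|_K$ is a compact subset of $A$. Let $B$ be an open ball containing $\sigma(K)$. Then $L\times\overline B$ is compact and disjoint from $A$. Let $U$ be a $D$-region separating the graph from $L\times\overline B$.

The set $U'=U\cap(\mathbb R^m\times B)$ is a $(D+2)$-region. By Lemma 10, $\pi(U')$ is a $(2D+6)^{k+1}$-region, and $2D+6\le4D$. This region contains $K$. Its closure lies in the closed set $\pi\big(\overline U\cap(\mathbb R^m\times\overline B)\big)$, which misses $L$. ∎

### 3.3 The Generic Case

**Theorem 12.** *Let $S\subseteq\mathbb R^\ell$ be defined by (1), and put $\Delta=(128v^2sd)^N$. Then $\partial S$ lies in the zero set of a nonzero polynomial of degree at most $\Delta$, and $S$ has at most $\Delta^\ell$ connected components.*

*Proof.* For $0\le i\le\omega$, let $A_i$ be the set defined by (1) with the first $i$ quantifier blocks deleted, so that $A_0=S$. Put

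$$D_i=\frac{(128v^2sd)^{N_{i+1}}}{16v},$$

where $N_{\omega+1}=1$. Each $D_i$ is an integer that is at least 8. We show by downward induction that $A_i$ is $D_i$-separable.

For $i=\omega$ this follows from Lemma 8, since $4(v+1)sd\le8vsd=D_\omega$. Suppose it holds for some $i\ge1$, and write $k=k_i$. The set $A_{i-1}$ lies in a space of dimension at most $v-1$, so by Lemma 11 it is $v(4D_i)^{k+1}$-separable. Since $k\ge1$ we have $16v^2\le(4v)^{k+1}$, and therefore

$$v(4D_i)^{k+1}\le\frac{(16vD_i)^{k+1}}{16v}=D_{i-1}.$$

This completes the induction. Thus $S$ is $D_0$-separable, with $D_0\le\Delta/16$.

*The boundary.* Choose countable dense subsets of $S$ and of its complement, and exhaust them by increasing sequences of finite sets $K_j$ and $L_j$. Let $U_j$ be a $D_0$-region separating $K_j$ from $L_j$. An open ball centred on $\partial S$ meets both $K_j$ and $L_j$ for all large $j$, and so it meets $\partial U_j$. Now apply Lemma 9.

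*The components.* Let $S_1,\dots,S_M$ be the components of $S$. They are finite in number and closed in $S$. Hence the sets

$$V_i=\{y:\operatorname{dist}(y,S_i)<\operatorname{dist}(y,S_j)\text{ for all }j\ne i\}$$

are open and disjoint, and $S_i\subseteq V_i$. Choose points $a_i\in S_i$ and an open ball $B$ containing them. The compact set $L=\overline B\setminus\bigcup_iV_i$ misses $S$. Let $U$ be a $D_0$-region separating $\{a_1,\dots,a_M\}$ from $L$. Then $U\cap B\subseteq\bigcup_iV_i$, and $\partial(U\cap B)\subseteq Z(P)$ for a nonzero $P$ of degree at most $D_0+2\le\Delta/12$.

For each $i$, the nonempty open set $U\cap B\cap V_i$ contains a point outside $Z(P)$. The component of $\mathbb R^\ell\setminus Z(P)$ through this point misses $\partial(U\cap B)$. So it lies in $U\cap B$ and, being connected, in $V_i$. These $M$ components are therefore distinct, and (F4) gives $M\le6(\Delta/6)^\ell\le\Delta^\ell$. ∎

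## 4 The Exact Exponent for Every Prefix

We can now combine the two methods. Recall the exponent $E$ from (2).

**Theorem 13.** *Fix a prefix and a number $\ell\ge1$ of free variables, and let $d\ge1$ and $s\ge12v^4$. The largest number $M$ of connected components of a set defined by (1) satisfies*

$$\left(\frac{sd}{24v^4}\right)^{E}\le M\le\big(128v^2sd\big)^{E}.$$

*The lower bound is attained by a finite set.*

*Proof.* Suppose first that $Q_1=\forall$ or $\omega=0$, so that $E=\ell N$. The upper bound is Theorem 12.

For the lower bound, let $q=\lfloor s/(12v^4)\rfloor$, so that $q\ge s/(24v^4)$. By (3), the set

$$\{y\in I^\ell:f^N(y_1)=\dots=f^N(y_\ell)=\tfrac12\}$$

has exactly $(qd)^{\ell N}$ points. If $\omega=0$, it is defined by $\bigwedge_t\big(y_t\in I\wedge G(y_t,\frac12)\big)$, which has at most $7qv\le s$ polynomials. Otherwise it is defined by the formula of Lemma 3 with $b=\frac12$.

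We count the polynomials in that formula, using $\kappa+1\le v$. There are at most $v(v+1)\le2v^2$ pairs $(u,u')$. Each $\Gamma(u,u')$ contains at most $v^2$ copies of $G$, and each copy has at most $5q$ polynomials. The comparisons with integers involve at most $2v^2$ more. The total is at most $12v^4q\le s$.

Now suppose that $Q_1=\exists$. Deleting the first block leaves a formula covered by the first case. It has $\ell+k_1$ free variables, the same $v$, and exponent $(\ell+k_1)N/(k_1+1)=E$. A projection cannot increase the number of components, so the upper bound follows.

For the lower bound, let $\Phi'(y,x^1)$ be the formula from the first case, and let $X\subseteq\mathbb R^{\ell+k_1}$ be the finite set it defines. Choose an invertible linear map $\Lambda$ whose first coordinate is injective on $X$. Then $\exists x^1\,\Phi'\big(\Lambda^{-1}(y,x^1)\big)$ defines a set of $|X|$ points. The substitution increases neither the number of polynomials nor their degrees. ∎

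In particular, for a fixed prefix the largest number of components is $\Theta\big((sd)^E\big)$. The case $\ell=1$ shows that the exponent $N$ in the degree bound of Theorem 12 is optimal. It also shows that the factor $s^N$ in the bound of Basu, Pollack and Roy cannot be improved.

The following table compares the bounds on the number of components for one free variable. In the last two rows the prefix is fixed.

| Source | Lower bound | Upper bound |
|---|---|---|
| Davenport and Heintz [9] | $2^{2^{n/5+O(1)}}$ | |
| Brown and Davenport [4] | $2^{2^{n/3+O(1)}}$ | |
| Theorem 4 | $2^{2^n}$ | |
| Basu, Pollack and Roy [1] | | $s^N d^{O(k_1)\cdots O(k_\omega)}$ |
| Theorem 13 | $\Omega\big((sd)^N\big)$ | $O\big((sd)^N\big)$ |

## 5 Final Comments and Future Directions

Theorem 4 shows that the repeated squaring in the projection phase of CAD cannot be avoided in the worst case, whatever projection operator or variable order is used. Theorem 13 refines this to individual blocks: a block of $k$ quantifiers multiplies the exponent by $k+1$, which is the number of pieces into which $k$ points cut a claim.

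Theorem 12 is a statement about the defined set, and its proof does not give an algorithm. For one free variable it implies that a quantifier-free equivalent with $O(\Delta)$ atoms exists, if real constants are allowed. Can one be computed in time $(vsd)^{O(N)}$ for every prefix? For several free variables, is there always a quantifier-free equivalent whose polynomials have degree at most $(v^{O(1)}sd)^N$?

We have counted only connected components. It would be interesting to know whether the sum of all Betti numbers has the same order of growth, which would sharpen the bound of [15].

Finally, our encoding of a pivot and a cut point in one variable relies on the order of the real line. Over the complex numbers there is no order to use, and we do not know whether $n$ quantifiers can then force a double exponent of $n-o(n)$.
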